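\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Eq}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\stay}{\mathrm{stay}}
\newcommand{\exit}{\mathrm{exit}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\noisy}{\mathrm{noisy}}
\newcommand{\dist}{\operatorname{dist}}

\title{The limit set of equilibrium payoffs\\ of a stochastic game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The value of a finite zero-sum stochastic game converges as the players become patient. For non-zero-sum games, a limit set of equilibrium payoffs has been obtained under assumptions such as irreducibility, and Renault and Ziliotto showed that in general the sets of exact equilibrium payoffs can oscillate forever. We prove that a vanishing tolerance removes the oscillations in every finite stochastic game, with any number of players: the sets of approximate Nash equilibrium payoffs converge, and the limit is the same for discounted and finite-horizon games. When public randomization is available, we identify the limit by a folk theorem that needs no assumption on the game, and we show that exact equilibrium payoffs can still diverge. The proof builds on the determinant method with which Oliu-Barton computes the values of zero-sum games.
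\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
In a stochastic game \cite{Shapley}, finitely many players act repeatedly, and their actions determine both the current rewards and the law of the next state. If $g^i_m$ is the reward of player $i$ at stage $m$, she maximizes the expectation of $\sum_{m\ge1}\la(1-\la)^{m-1}g^i_m$ in the \emph{$\la$-discounted game}, and that of $\frac1T\sum_{m\le T}g^i_m$ in the \emph{$T$-stage game}.

Which payoffs are compatible with equilibrium when $\la$ is small or $T$ is large? With a single state the answer is the folk theorem. With two opposed players it is the limit value. For a general stochastic game, it has been open whether any limit set describes the answer. We show that one does, provided that equilibria are allowed an error which goes to $0$ with $\la$. Some error is unavoidable, and a small power of $\la$ is enough.

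\paragraph{Notation.} For an initial state $k$ and $\ep\ge0$, we write $\Eq^\ep_\la(k)$ and $\Eq^\ep_T(k)$ for the sets of Nash $\ep$-equilibrium payoffs of the $\la$-discounted game and of the $T$-stage game. Sets converge in the Hausdorff distance.

\subsection{State of the art}
Bewley and Kohlberg \cite{BK} proved that the discounted and finite-horizon values of a zero-sum stochastic game have a common limit. Their semi-algebraic argument extends to the minmax values of multiplayer games \cite{Neyman}, and to the payoffs of \emph{stationary} equilibria \cite{RZ1}. It does not extend to general equilibria, which depend on infinitely many parameters. Attia and Oliu-Barton \cite{AOB} found a determinantal formula for the limit value. Oliu-Barton \cite{OB} derived from it an explicit discount rate below which the discounted value is close to its limit.

The folk theorems of Dutta \cite{Dutta}, Fudenberg and Yamamoto \cite{FY}, and H\"orner, Sugaya, Takahashi and Vieille \cite{HSTV} describe the limit of the whole set of equilibrium payoffs. They assume that the initial state is asymptotically irrelevant, for instance because the game is irreducible. This excludes irreversible decisions with lasting consequences.

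Without such an assumption, the known results on the limit are mostly negative. In an absorbing game of Sorin \cite{Sorin}, the exact discounted equilibrium payoffs are far from the uniform ones. Renault and Ziliotto \cite{RZ1} constructed two-player games in which $\Eq^0_\la(k)$ diverges, even after perturbing the rewards or adding normal-form correlation. When the state is hidden, even a converging selection may fail to exist \cite{RZ2}. Recent work on undiscounted equilibria \cite{LA} concerns their existence, which is a different question. To our knowledge, it was not known whether the divergence in \cite{RZ1} can survive a small tolerance, or public randomization at every stage.

\subsection{Main results}
We answer both questions. Approximate equilibrium payoffs converge in every finite stochastic game, with or without public randomization (Theorem~1). Exact ones can diverge even with public randomization (Proposition~\ref{example}). With public randomization, the limit set is described by two one-stage conditions, individual rationality and indifference (Theorem~2). The main step is a quantitative statement: any strategy profile can be imitated at any other small discount rate, without noticeably changing the payoffs or increasing the gains from deviations (Theorem~3).

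The idea that we take from \cite{AOB,OB} is to write a stationary payoff as a quotient $d^k/d^0$ by Cramer's rule, and to study $d^k-z\,d^0$. This expression is affine in the mixed action used at each state, so that finitely many profiles suffice to control its sign. For each of them it is a polynomial in the discount rate whose lowest term dominates below an explicit threshold. Neither fact requires the game to be zero-sum. Most of our work consists in reducing the comparison of arbitrary profiles to one stationary problem to which these facts apply.

The reduction uses the promised payoffs of Abreu, Pearce and Stacchetti \cite{APS}, Krylov's smoothing of subsolutions \cite{Krylov}, state-dependent correctors in the spirit of Evans \cite{Evans}, and a result of Alon, Gunby, He, Shmaya and Solan \cite{AGHSS} on identifying a deviator.

\subsection{Organisation of the paper}
Section~\ref{sec2} contains the model, the statements and the earlier results that we use. Section~\ref{sec3} compares two discount rates and ends with the proof of Theorem~3. Section~\ref{sec4} proves Theorems~1 and~2 and gives the example.

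\section{Stochastic games}\label{sec2}

\subsection{Model and notation}
We use the following conventions.
\begin{itemize}
\item $I=\{1,\dots,N\}$ is the set of players and $K$ is a set of $n$ states.
\item $A^i$ is the finite action set of player $i$, $A=\prod_iA^i$ and $X=\prod_i\Delta(A^i)$. The action sets may depend on the state; we leave this out of the notation.
\item $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the supremum norm. Inequalities between vectors, the operations $\wedge$ and $\vee$, and the addition of a scalar to a vector are coordinatewise.
\item $C$ denotes positive constants that depend only on the game and may change from line to line.
\end{itemize}

\paragraph{Model.} The game is given by rewards $g:K\times A\to[0,1]^N$ and transitions $q:K\times A\to\Delta(K)$. In state $k$ the players choose $a\in A$ simultaneously and receive $g(k,a)$. The next state $k'$ is drawn from $q(\cdot\,|\,k,a)$, and everybody observes the \emph{outcome} $(a,k')$. For $x\in X$, we write $\PP_x$ and $\E_x$ for the law of the outcome and its expectation, the current state being understood. We write $\E_x[\,\cdot\,|\,a^i]$ when $x^i$ is replaced by the action $a^i$. This is defined for every $a^i\in A^i$, whether or not $x^i(a^i)>0$.

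\paragraph{Strategies.} A \emph{profile} $\si$ consists of a behavior strategy for each player. In the version \emph{with lotteries}, it also assigns to each history a lottery with finitely many results, which is drawn and announced at the start of the stage. Lotteries do not affect rewards or transitions, and a deviating player cannot alter the rule that selects them. Unless stated otherwise, our results hold in both versions. A \emph{node} is a history that ends with the current state and, if there is one, the result of the current lottery.

\paragraph{Payoffs and equilibria.} Let $\ga_\la(k,\si)\in[0,1]^N$ be the discounted payoff from state $k$, and let
\[b^i_\la(k,\si):=\sup\nolimits_{\tau^i}\ga^i_\la(k,\tau^i,\si^{-i})\]
be the best-reply payoff of player $i$. The profile $\si$ is an \emph{$\ep$-equilibrium} if $b_\la(k,\si)\le\ga_\la(k,\si)+\ep$. The definitions for the $T$-stage game are the same. We often view discounting as a random ending: after each stage the game \emph{ends} with probability $\la$, and only the last reward is paid.

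\paragraph{Spectators.} One may add $2N$ players who have a single action and whose rewards are $g^i$ and $1-g^i$, for $i\in I$. We call them \emph{spectators}. Their best-reply payoffs are $\ga^i_\la$ and $1-\ga^i_\la$. Hence an upper bound on $b_\la$ in the enlarged game controls the original payoff from both sides.

\subsection{Main results}

\paragraph{Theorem 1.} \emph{For every finite stochastic game there are $\alpha,C>0$ and nonempty compact sets $\Eq^\ep(k)$, for $\ep\ge0$ and $k\in K$, with the following properties.}
\begin{itemize}
\item[$(i)$] \emph{If $\ep(\la)\to0$ and $\ep(\la)\ge C\la^\alpha$, then $\Eq_\la^{\ep(\la)}(k)\to\Eq^0(k)$ as $\la\to0$. If $\ep(T)\to0$ and $\ep(T)\ge CT^{-\alpha}$, then $\Eq_T^{\ep(T)}(k)\to\Eq^0(k)$ as $T\to\infty$.}
\item[$(ii)$] \emph{For every $\ep>0$ outside a countable set, $\Eq^\ep_\la(k)$ and $\Eq^\ep_T(k)$ converge to $\Eq^\ep(k)$. With lotteries, this holds for every $\ep>0$.}
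\end{itemize}

We next describe $\Eq^0(k)$. Let $v^i(k)$ be the limit of the discounted minmax values of player $i$ (see Theorem~\ref{minmax}). Fix a rate $\mu$ and a profile $\si$. At a node $\nu$, let $\si(\nu)\in X$ be the mixed actions, $\ga(\nu)$ the continuation payoff, and $\ga(\nu,a^i)$ the continuation payoff given that player $i$ now plays $a^i$. A stage with node $\nu$ and realized actions $a$ is \emph{$\delta$-regular} if, for every player $i$,
\begin{align}
\max_{\tilde a^i\in A^i}\E_{\si(\nu)}[v^i(k')\,|\,\tilde a^i]&\le\ga^i(\nu)+\delta,\label{IR}\\
|\ga^i(\nu,a^i)-\ga^i(\nu)|&\le\delta.\label{IND}
\end{align}
The profile is \emph{$\delta$-stable at rate $\mu$} from $k$ if, with probability at least $1-\delta$, all the stages played before the game ends are $\delta$-regular.

\paragraph{Theorem 2.} \emph{With lotteries, $w\in\Eq^0(k)$ if and only if, for every $\delta>0$, there are a rate $\mu\le\delta$ and a profile $\si$ that is $\delta$-stable at rate $\mu$ from $k$ and satisfies $\|\ga_\mu(k,\si)-w\|\le\delta$.}

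\medskip
Theorem 1 follows from the next result, which is a non-zero-sum counterpart of \cite[Theorem 3]{OB}.

\paragraph{Theorem 3.} \emph{For every finite stochastic game there are $\alpha,C>0$ such that, for all $\la,\mu\in(0,1]$, every state $k$ and every profile $\si$, some profile $\si'$ satisfies}
\[\|\ga_\la(k,\si')-\ga_\mu(k,\si)\|\le C(\la\vee\mu)^\alpha\quad\text{and}\quad b_\la(k,\si')\le b_\mu(k,\si)+C(\la\vee\mu)^\alpha.\]

\paragraph{Comments.}
\begin{enumerate}
\item The tolerance in Theorem 1 cannot be set to zero. This is shown in \cite{RZ1} without lotteries, and in Proposition~\ref{example} with them. The set $\Eq^0(k)$ contains every accumulation point of exact equilibrium payoffs and every uniform equilibrium payoff.
\item In Theorem 2 the error $\delta$ is allowed at each of about $1/\mu$ stages, so a stable profile need not itself be an approximate equilibrium. Related one-stage conditions appear in the undiscounted theory \cite{Simon,Solan,SV}. With one state, i.i.d.\ lotteries over pure actions show that $\Eq^0$ is the usual set of feasible and individually rational payoffs.
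\item Our results are about Nash equilibria. Under their stronger hypotheses, \cite{Dutta,FY,HSTV} obtain exact perfect equilibria. We do not prove a subgame-perfect version of Theorem~1. The exponent $\alpha$ that we obtain is very small.
\end{enumerate}

\subsection{Selected past results}
The first statement collects results of Fink \cite{Fink} and Neyman \cite{Neyman}.

\begin{theorem}\label{minmax}
Every discounted game has an equilibrium. For each player $i$, the equation
\[v^i_\la(k)=\min_{x\in X}\max_{a^i}\E_x[\la g^i+(1-\la)v^i_\la(k')\,|\,a^i]\qquad(k\in K)\]
has a unique solution. One has $b^i_\la(k,\si)\ge v^i_\la(k)$ for all $\si$, and the opponents of $i$ have stationary strategies that give equality at every state. The map $\la\mapsto v_\la$ is bounded and semi-algebraic. Hence it has a limit $v$ at $0$, and $\|v_\la-v\|\le C\la^{1/C}$.
\end{theorem}

Letting $\la\to0$ in the equation shows that \eqref{IR} implies $v^i(k)\le\ga^i(\nu)+\delta$, where $k$ is the state at $\nu$. The second result is a case of the all minors matrix tree theorem \cite{Chaiken}.

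\begin{theorem}\label{forest}
Consider a square matrix of size $p$ with off-diagonal entries $-P_{kk'}$ and row sums $y_k$. Each entry of its adjugate is a homogeneous polynomial of degree $p-1$ in the variables $P_{kk'}$ $(k\ne k')$ and $y_k$, with nonnegative integer coefficients.
\end{theorem}

The third is due to Alon et al.\ \cite{AGHSS}. We recall their argument, in the form that we need.

\begin{lemma}\label{blame}
Fix $\la$, $k$, $\si$ and a set $Z$ of nodes, none of which extends another. Suppose that under $\si$ the set $Z$ is reached before the end with probability at most $\ep$. Then there is a map $j:Z\to I$ such that, for every player $i$ and every deviation of $i$, the probability of reaching before the end a node $\nu\in Z$ with $j(\nu)\ne i$ is at most $2N^2\sqrt\ep$.
\end{lemma}

\begin{proof}
Fix one deviation for each player. Let $P(\nu)$, $P_i(\nu)$ and $P_{il}(\nu)$ be the probabilities of reaching $\nu$ when nobody deviates, when $i$ does, and when $i$ and $l\ne i$ do. Then $P_iP_l=PP_{il}$. If $j(\nu)$ maximizes $P_j(\nu)$, the Cauchy--Schwarz inequality gives
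\[\sum_i\sum_{\nu:\,j(\nu)\ne i}P_i(\nu)\le\sum_{i\ne l}\sum_{\nu\in Z}\sqrt{P(\nu)P_{il}(\nu)}\le N^2\sqrt\ep.\]
The left side extends to a continuous affine function on the compact convex set $\Delta(I)^Z$ of randomized maps. It is also affine in $(P_i)_i$, which ranges over a convex set by Kuhn's theorem. By the minimax theorem, one randomized map achieves the bound against all deviations. Selecting its most likely player at each node at most doubles the bound.
\end{proof}

\section{Asymptotic properties of the payoffs}\label{sec3}
We first compare two discount rates for stationary profiles. We then express best-reply payoffs through a control problem, and reduce the comparison for that problem to the stationary case.

\subsection{Bounds from the Cramer determinants}\label{sec31}
Fix a nonempty set $S\subset K$. At each $k\in S$, label every outcome $(a,k')$ as a \emph{stay} or an \emph{exit}, in such a way that stays have $k'\in S$. Fix numbers $G(k,a)$ and $G^*(k,a,k')$ of absolute value at most $B$. For $x=(x_k)_k\in X^S$, let $\Gamma_\la(x)\in\R^S$ be the fixed point of the monotone contraction
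\[\Phi_{\la,x}(u)(k):=\E_{x_k}\big[\la G+(1-\la)\big(\one_\stay\,u(k')+\one_\exit\,G^*\big)\big].\]
Set $\theta_{\la,x}(k):=\la+(1-\la)\PP_{x_k}(\exit)$. For $t\in\R$ one has $\Phi_{\la,x}(u+t)=\Phi_{\la,x}(u)+t-t\theta_{\la,x}$. Consequently
\begin{equation}\label{comp}
u\ge\Phi_{\la,x}(u)-t\theta_{\la,x}\ \Longrightarrow\ u+t\ge\Gamma_\la(x),
\end{equation}
and the same holds with both inequalities reversed.

\begin{lemma}\label{cramer}
Let $k\in S$, $x\in X^S$, $r\in(0,1)$ and $\la,\mu\in(0,\frac12]$. There is $z\in X^S$ with $\|z-x\|\le r$ and
\[\Gamma_\la(z)(k)\le\Gamma_\mu(x)(k)+CB(\la+\mu)\,r^{-nN}.\]
\end{lemma}

\begin{proof}
For $z\in X^S$ and $l\in S$, let $P_{ll'}$ be the probability of a stay that leads to $l'$, and let $e_l$ be the probability of an exit. Put $G_l=\E_{z_l}[G]$ and $G^*_l=\E_{z_l}[\one_\exit G^*]$. With $t=\la/(1-\la)$, the vector $\Gamma_\la(z)$ solves
\[\big((1+t)\mathrm{Id}-P\big)\,\Gamma=(tG_l+G^*_l)_{l\in S}.\]
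The matrix has row sums $t+e_l$. If $(c_l)_l$ is the $k$-th row of its adjugate, Cramer's rule gives $\Gamma_\la(z)(k)=d^k(t,z)/d^0(t,z)$, where
\begin{equation}\label{dets}
d^k=\sum_lc_l\,(tG_l+G^*_l),\qquad d^0=\sum_lc_l\,(t+e_l)>0.
\end{equation}

As in \cite{AOB,OB}, we linearize this quotient. For $t=\mu/(1-\mu)$, set
\[W(z):=d^k(t,z)-\Gamma_\mu(x)(k)\,d^0(t,z).\]
In both determinants, row $l$ depends only on $z_l$ and is affine in each $z^i_l$. Thus $W$ is affine in each $z^i_l$ separately, and $W(x)=0$. Let $Q=\lceil1/r\rceil$. Each $x^i_l$ is an average of probability vectors obtained by rounding its coordinates up or down to multiples of $1/Q$. Hence some rounding $z$ of $x$ satisfies $W(z)\le0$, that is, $\Gamma_\mu(z)(k)\le\Gamma_\mu(x)(k)$.

For this $z$, the nonzero numbers among the $P_{ll'}$ and $e_l$ are at least $r^N/C$. Write $d^0=\sum_j\beta_jt^j$ and $d^k=\sum_j\beta'_jt^j$. By Theorem~\ref{forest} and \eqref{dets}, one has $|\beta_j'|\le B\beta_j$, and every nonzero $\beta_j$ lies in $[r^{nN}/C,\,C]$. If $\beta_{j_0}$ is the first nonzero coefficient, it follows that
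\[\left|\frac{d^k(t,z)}{d^0(t,z)}-\frac{\beta'_{j_0}}{\beta_{j_0}}\right|\le\frac{2B\sum_{j>j_0}\beta_jt^j}{\beta_{j_0}t^{j_0}}\le CB\,t\,r^{-nN}\qquad(0<t\le1).\]
We conclude by applying this estimate at both rates.
\end{proof}

\subsection{Promises}
Let $0<\eta\le\frac1{10}$, $\delta\ge0$ and $\la\in(0,1)$. Set
\[B_\eta(k):=\prod\nolimits_i\,[v^i(k)-\eta,\ 2+\eta].\]
A \emph{position} is a pair $(w,k)$ with $w\in B_\eta(k)$. We think of $w^i$ as a promise that player $i$ cannot obtain much more than $w^i$.

A \emph{$(\la,\eta,\delta)$-move} at $(w,k)$ consists of mixed actions $x\in X$, new promises $w'=w'(a,k')\in B_\eta(k')$ for all outcomes, and numbers $t^i(a^i)\in[-\delta,\delta]$ of mean zero under $x^i$, such that
\begin{equation}\label{move}
\E_x\big[\la(g^i-\eta)+(1-\la)w'^i\,\big|\,a^i\big]\le w^i+t^i(a^i)\qquad\text{for all $i$ and $a^i$.}
\end{equation}
For a function $\varphi$ from positions to $[0,1]$, set
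\[\mathcal T\varphi(w,k):=\min\Big\{1,\ \inf_{\text{moves}}(1-\la)\,\E_x[\varphi(w',k')]\Big\}.\]
The \emph{risk} $f_{\la,\eta,\delta}$ is the fixed point of $\mathcal T$. With lotteries it is the fixed point of $\operatorname{vex}\mathcal T$, where $\operatorname{vex}$ is the convex envelope in $w$ over $B_\eta(k)$. Both operators are contractions.

\begin{lemma}\label{basic}
The risk $f$ is lower semicontinuous and nonincreasing in $w$, and $f(w,k)=f(w\wedge1,k)$. Optimal moves exist wherever moves exist, and the convex envelope is attained by finite lotteries.
\end{lemma}

\begin{proof}
It suffices to check that the operators preserve the first three properties. Semicontinuity and attainment follow from compactness and Carath\'eodory's theorem. A move at $w$ is a move at any larger promise. Replacing $w'$ by $w'\wedge1$, and $t^i$ by $0$ when $w^i>1$, turns it into a move at $w\wedge1$. This deals with $\mathcal T$. For $\operatorname{vex}$, the mean of a lottery can be raised by raising its results, and a coordinate whose mean exceeds $1$ can be replaced by the constant $1$. Neither operation increases the cost.
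\end{proof}

The next lemma says that a promise has small risk when, and essentially only when, some profile fulfils it.

\begin{lemma}\label{risk}
\begin{itemize}
\item[$(i)$] If $\|v_\mu-v\|\le\eta$, then $f_{\mu,\eta,0}(b_\mu(k,\si),k)=0$ for all $k$ and $\si$.
\item[$(ii)$] For every position $(w,k)$ there is a profile $\si$ with
\[b_\la(k,\si)\le w+\eta+\|v_\la-v\|+2N^2\sqrt{f_{\la,\eta,0}(w,k)}.\]
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ By Theorem~\ref{minmax}, $b_\mu(k,\si)\in B_\eta(k)$. After the first lottery, if there is one, the mixed actions of $\si$ and the best-reply vectors of its continuations form a move. So the supremum of these risks over $(k,\si)$ is at most $1-\mu$ times itself.

$(ii)$ Start from $(w,k)$ and follow optimal lotteries and moves, updating the promise after every outcome. Let $Z$ be the set of nodes at which, for the first time, no move exists. By the fixed-point equation, $Z$ is reached before the end with probability $f_{\la,\eta,0}(w,k)$. Take $j$ from Lemma~\ref{blame}. From $\nu\in Z$ on, the opponents of $j(\nu)$ hold that player to her minmax value.

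Let player $i$ use any strategy. Consider the variable equal to her last reward minus $\eta$ if the game ends before $Z$ is reached, and to her promise $w^i(\nu)$ if $\nu\in Z$ is reached. By \eqref{move}, its expectation is at most $w^i$. Her expected payoff from $\nu$ is at most $w^i(\nu)+\eta+\|v_\la-v\|$ if $j(\nu)=i$, and at most $1\le w^i(\nu)+\eta+1$ otherwise. Lemma~\ref{blame} bounds the probability of the second case.
\end{proof}

\subsection{Comparing the risks at two discount rates}

\begin{proposition}\label{main}
There is $\kappa>0$, depending only on the game, such that the following holds for all small $\eta$. Let $\la,\mu,\delta\le\eta^\kappa$, with $\delta=0$ in the version without lotteries. Then for all $k$ and $w\in B_\eta(k)$ there is $y$ with $|y|\le\eta$ and
\[f_{\la,3\eta,0}(w+y,k)\le f_{\mu,\eta,\delta}(w,k)+18N\eta.\]
\end{proposition}

We smooth the first risk and look at the position where it exceeds the second by the most. Near that position we find a problem of the kind studied in Section~\ref{sec31}, whose payoff is low at rate $\mu$ and high at rate $\la$. Lemma~\ref{cramer} rules this out.

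\begin{proof}
Write $f=f_{\la,3\eta,0}$, $h=f_{\mu,\eta,\delta}$, $\hat g=g-\eta$ and $c=\eta^6$. In this proof, $O(\cdot)$ hides a factor of at most $C\eta^{-C}$. The scales $R_0,R,r,s$ chosen below are at most $\eta^{\kappa_0}$. The hidden factors do not depend on $\kappa_0$, and we fix $\kappa_0$ so large that every term $O(R_0)$ is negligible compared with $c$. Let $m$ be the number of triples $(k,a,k')$, and set
\[L:=3\cdot7^{m+1},\qquad\kappa:=\kappa_0L^n(nN+1).\]

\medskip\noindent\emph{Step 1: smoothing.} Let $\rho$ be the probability density on $\R^N$ proportional to $(1-|y/\eta|^2)_+^8$. Extend $f$ by $0$ outside its domain, put $\phi(t)=t+\eta t^2$, and define
\[F(w,k):=\int\phi\big(f(w+y,k)\big)\rho(y)\,dy+\eta\big(|w-3|^2-17N\big).\]
On $B_{2\eta}(k)$ the function $F$ is nonincreasing, its derivatives up to order three are $O(1)$, and
\begin{equation}\label{sandwich}
0\le\int f(w+y,k)\rho(y)\,dy-F(w,k)\le17N\eta.
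\end{equation}
Let $J(w,k):=(w,F,\nabla F,\nabla^2F)(w,k)$. Suppose that $x\in X$, $w\in B_{2\eta}(k)$ and $w'(a,k')\in B_{2\eta}(k')$ satisfy
\begin{equation}\label{tight}
\E_x[\la\hat g^i+(1-\la)w'^i\,|\,a^i]=w^i\qquad\text{for all $i$ and $a^i$.}
\end{equation}
We claim that
\begin{equation}\label{sub}
F(w,k)\le(1-\la)\,\E_x\big[F(w',k')-2c\,|J(w',k')-J(w,k)|^2\big].
\end{equation}

Adding a vector $y$ with $|y|\le\eta$ to $w$ and to every $w'$ gives a $(\la,3\eta,0)$-move. Hence $U=f(w+y,k)$ and $U'=f(w'+y,k')$ satisfy $U\le(1-\la)\E_x[U']$, and
\begin{align*}
(1-\la)\E_x\big[\phi(U')-\eta(U'-U)^2\big]&=(1-\la)\E_x\big[\phi(U)+\phi'(U)(U'-U)\big]\\
&\ge(1-\la)\phi(U)+\la U\phi'(U)\ge\phi(U).
\end{align*}
Also, \eqref{tight} gives $w=\E_x[\la\hat g+(1-\la)w']$, so that
\[(1-\la)\E_x\big[|w'-3|^2-|w'-w|^2\big]\ge|w-3|^2-\la|\E_x[\hat g]-3|^2\ge|w-3|^2-17N\la.\]
Together these prove \eqref{sub} with $2c\,|J(w',k')-J(w,k)|^2$ replaced by $\eta\omega^2$, where
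\[\omega^2:=|w'-w|^2+\int\big(f(w'+y,k')-f(w+y,k)\big)^2\rho(y)\,dy.\]
To differentiate the integral in $F$, we differentiate $\rho$. A derivative $\partial\rho$ of order at most two satisfies $\int(\partial\rho)^2/\rho\le C\eta^{-4}$. By the Cauchy--Schwarz inequality, $|J(w',k')-J(w,k)|^2\le C\eta^{-4}\omega^2$. This proves \eqref{sub} for small $\eta$.

\medskip\noindent\emph{Step 2: localization.} Let $M$ be the maximum of $F-h$ over the positions $(w,k)$ with $w\in B_\eta(k)$. By \eqref{sandwich}, it suffices to prove that $M\le\eta$. Suppose that $M>\eta$. By Lemma~\ref{basic}, the maximum is attained at some $(\bar w,\bar k)$ with $\bar w\le1$. Let $\ell$ be the affine function tangent to $F(\cdot,\bar k)$ at $\bar w$, and set
\[\tilde F:=F-\ell,\qquad\tilde h:=h+M-\ell\ge\tilde F,\qquad H(y):=\tfrac12\,y^\top\nabla^2F(\bar w,\bar k)\,y-c|y|^2.\]
With lotteries $f$ is convex, so that $H(y)\ge(\eta-c)|y|^2$. We measure how far a position is from $(\bar w,\bar k)$ by
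\[D(w,k):=|J(w,k)-J(\bar w,\bar k)|+(\tilde h-\tilde F)(w,k).\]

At most $n-1$ of the numbers $\min_wD(w,k)$ are positive. Hence, for some $R_0=\eta^{\kappa_0L^j}$ with $0\le j<n$, none of them lies in $(s,R_0]$, where $s:=R_0^L$. Let $S$ be the set of states for which this minimum is at most $s$. It contains $\bar k$. For $k\in S$ one has $J(\bar w,k)-J(\bar w,\bar k)=O(s)$. Setting $u'(k):=\tilde F(\bar w,k)$, we get $u'(k)=O(s)$, $u'(\bar k)=0$, and
\begin{equation}\label{taylor}
\tilde F(\bar w+y,k)=u'(k)+H(y)+c|y|^2+O(s|y|+|y|^3)\qquad(|y|\le R_0).
\end{equation}

For $k\in S$, let $w_k$ attain
\begin{equation}\label{udef}
u(k):=\min\big\{\tilde h(w,k)-H(w-\bar w):\ w\in B_\eta(k),\ |w-\bar w|\le R_0\big\}.
\end{equation}
Clearly $u(\bar k)\le0$. Testing a minimizer of $D(\cdot,k)$ gives $u(k)\le O(s)$. On the other hand, \eqref{taylor} gives
\[u(k)\ge(\tilde h-\tilde F)(w_k,k)+\tfrac c2|w_k-\bar w|^2-O(s).\]
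It follows that $D(w_k,k)=O(\sqrt s)\le s^{1/3}$. Since $F\le1$ and $M>\eta$, it also follows that $h(w_k,k)<1$.

We have $h(w_k,k)=\mathcal Th(w_k,k)$. This needs an argument only with lotteries. In that case, a nontrivial optimal lottery would make the convex function $h(\cdot,k)$ affine on a segment centred at $w_k$. This contradicts \eqref{udef}, because $H$ is strictly convex.

Thus there is a move $(x_k,w')$ at $(w_k,k)$ with $h(w_k,k)=(1-\mu)\E_{x_k}[h(w',k')]$. As $w_k\le1+R_0$, we can raise the new promises towards $2+\eta$ until every inequality \eqref{move} is an equality. The move remains optimal because $h$ is nonincreasing. From now on, $w'=w'(k,a,k')$ denotes these promises. They satisfy
\begin{equation}\label{mutight}
w_k=\E_{x_k}[\mu\hat g+(1-\mu)w'],\qquad\E_{x_k}[w'^i-w_k^i\,|\,a^i]=O(\mu+\delta).
\end{equation}

\medskip\noindent\emph{Step 3: the stationary problem.} There are at most $m$ numbers $D(w',k')$. Hence, for some $R=R_0^{7^j}$ with $0\le j\le m$, none of them lies in $(r,R]$, where $r:=R^7$. Note that $r\ge s^{1/3}$, and that $\la,\mu,\delta\le r^{nN+1}$ by the choice of $\kappa$. An outcome is \emph{near} if $D(w',k')\le r$, and \emph{far} otherwise. A near outcome has $k'\in S$ and $|w'-\bar w|\le r$.

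Without lotteries, small random changes of the promise may lower the risk, so we must record when the players are able to produce them. Let $I_0$ be the set of players $j$ such that $H(e)<0$ for some vector $e$ with $e^j=0$. At $k\in S$, let $\bar a^i$ be a most likely action under $x^i_k$. If $H$ takes a negative value, we call $a\in A$ \emph{noisy} in each of the following cases:
\begin{itemize}
\item[(a)] $q(\cdot\,|\,k,a)$ is not a Dirac measure;
\item[(b)] $a^j\ne\bar a^j$ and $a^l\ne\bar a^l$ for two distinct players $j$ and $l$;
\item[(c)] $a^j\ne\bar a^j$ for some $j\in I_0$.
\end{itemize}
If $H\ge0$, which is always the case with lotteries, no $a$ is noisy.

An outcome is an \emph{exit} if it is far or if $a$ is noisy. Otherwise it is a \emph{stay}. We use the notation of Section~\ref{sec31} with
\[G(k,a):=M-\ell(\hat g(k,a)),\qquad G^*(k,a,k'):=\tilde h(w',k').\]
These numbers are $O(1)$.

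\medskip\noindent\emph{Step 4: the payoff at rate $\mu$.} We show that $x=(x_k)_{k\in S}$ satisfies
\begin{equation}\label{upper}
\Gamma_\mu(x)(\bar k)\le O(r).
\end{equation}
Fix $k\in S$, and write $\E=\E_{x_k}$ and $\theta=\theta_{\mu,x}(k)$. Let $Y:=(w'-w_k)\one_\stay$. Then $Y=O(r)$, and $\E[Y]=O(\theta)$ by \eqref{mutight}. We first prove that
\begin{equation}\label{quad}
\E[H(Y)]\ge-O(r\theta).
\end{equation}
This is clear if $H\ge0$. Otherwise there are no lotteries, and $\delta=0$. We use Hoeffding's decomposition $Y=Y_0+\sum_{j\in I}Y_j+Y_*$, where $Y_0=\E[Y]$ and $Y_j=\E[Y|a^j]-Y_0$. The actions are independent, so the terms are orthogonal and
\[\E[H(Y)]=H(Y_0)+\sum\nolimits_j\E[H(Y_j)]+\E[H(Y_*)].\]
Each of $Y_0$, $Y_j$ and $Y_*$ is $O(r)$, and $H(Y_0)=O(r\theta)$. We bound the remaining terms in turn.
\begin{itemize}
\item If $j\in I_0$, then $\E|Y_j|^2=O(r^2)\,\PP(a^j\ne\bar a^j)=O(r^2\theta)$ by (c).
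\item If $j\notin I_0$, then $H\ge0$ on the hyperplane $y^j=0$, so that $H(Y_j)\ge-O(r|Y^j_j|)$. By \eqref{mutight}, $\E[Y^j|a^j]=O(\mu+\PP(\exit\,|\,a^j))$. Hence $\E|Y^j_j|=O(\theta)$.
\item If $a$ is not noisy, then it determines $k'$ and differs from $\bar a$ in at most one coordinate. On this event, $Y$ therefore agrees almost surely with a sum $\sum_j\psi_j(a^j)$ whose terms are $O(r)$. Since $Y_*$ is the residual of the orthogonal projection of $Y$ onto all sums of functions of single actions, $\E|Y_*|^2=O(r^2)\,\PP(\noisy)=O(r^2\theta)$.
\end{itemize}
This proves \eqref{quad}.

The optimality of the move and \eqref{mutight} give $\tilde h(w_k,k)=\E[\mu G+(1-\mu)\tilde h(w',k')]$. On a stay, \eqref{udef} gives $\tilde h(w',k')\ge u(k')+H(w_k-\bar w+Y)$. Expanding the quadratic form, and using $|w_k-\bar w|\le r$, $\E[Y]=O(\theta)$ and \eqref{quad}, we find
\[(1-\mu)\,\E\big[\one_\stay H(w_k-\bar w+Y)\big]\ge H(w_k-\bar w)-O(r\theta).\]
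Hence $u(k)\ge\Phi_{\mu,x}(u)(k)-O(r)\theta$. Now \eqref{upper} follows from \eqref{comp} and $u(\bar k)\le0$.

\medskip\noindent\emph{Step 5: the payoff at rate $\la$.} We show that every $z\in X^S$ with $\|z-x\|\le r$ satisfies
\begin{equation}\label{lower}
\Gamma_\la(z)(\bar k)\ge cR^6/C.
\end{equation}
Fix $k\in S$ and write $\E=\E_{z_k}$, $\PP=\PP_{z_k}$. If $\PP(\noisy)>0$, we choose a unit vector $e$ with $H(e)<0$ and a function $\xi(a,k')\in[-1,1]$ such that
\begin{equation}\label{xi}
e^i\,\E[\xi|a^i]=0\ \text{ for all }i,a^i,\qquad\E[\xi^2]\ge\PP(\noisy)/C,\qquad\E|\xi|\le C\,\PP(\noisy).
\end{equation}
The noisy event is the union of at most $C$ events: a given action profile of type (a), a given pair in (b), or a given player in (c). Take the most likely one, and let $\xi_j:=\one_{a^j\ne\bar a^j}-\PP(a^j\ne\bar a^j)$.
\begin{itemize}
\item For a profile $a_0$ of type (a), pick $k_0$ with $q_0:=q(k_0|k,a_0)\in(0,1)$, and let $\xi=\one_{a=a_0}(\one_{k'=k_0}-q_0)$.
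\item For a pair $j,l$, let $\xi=\xi_j\xi_l$.
\item For a player $j\in I_0$, let $\xi=\xi_j$ and choose $e$ with $e^j=0$.
\end{itemize}
Since $\PP(a^j=\bar a^j)\ge1/(2|A^j|)$, \eqref{xi} holds in each case. If $\PP(\noisy)=0$, take $\xi=0$ and any $e$.

We now define new promises, starting from $(\bar w,k)$:
\[w'':=\bar w+(w'-\bar w)\one_\far+R^3\xi e+y.\]
Here $y^i=y^i(a^i)$ is the unique correction for which $(z_k,\bar w,w'')$ satisfies \eqref{tight}. By \eqref{xi},
\[y^i(a^i)=O(\la)-\E[(w'^i-\bar w^i)\one_\far\,|\,a^i].\]
Thus $\E|y|=O(\la+\PP(\far))$. Moreover $y=O(r)$. Indeed, replacing $z_k$ by $x_k$, dropping the indicator, and replacing $\bar w$ by $w_k$ each change the last expectation by $O(r)$, and then \eqref{mutight} applies. In particular $w''-w'=O(R^3)$ for every outcome, so that $w''\in B_{2\eta}(k')$. Likewise $\bar w\in B_{2\eta}(k)$. Subtracting $\ell$ in \eqref{sub} gives
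\begin{equation}\label{start}
u'(k)\le\E\big[\la(G-M)+(1-\la)V\big],\quad V:=\tilde F(w'',k')-2c\,|J(w'',k')-J(\bar w,k)|^2.
\end{equation}

On a far outcome, one of the two terms of $D(w',k')$ exceeds $R/2$. Therefore
\[V\le\tilde F(w',k')-2c\,|J(w',k')-J(\bar w,\bar k)|^2+O(R^3)\le G^*-cR^2/4.\]
On a near outcome, $w''=\bar w+y'$ with $y'=R^3\xi e+y$. By \eqref{taylor}, and because $w$ is a component of $J$,
\begin{align*}
V&\le u'(k')+H(y')-\tfrac c2|y'|^2+O(s|y'|)\\
&\le u'(k')-\tfrac c2R^6\xi^2+O(R^3|y|+s|\xi|).
\end{align*}
If a near outcome is an exit, then $a$ is noisy, and $u'(k')\le G^*+O(r)$ because $G^*\ge\tilde F(w',k')=O(r)$. Taking expectations and using \eqref{xi}, we obtain
\begin{align*}
\E[V]\le{}&\E\big[\one_\stay u'(k')+\one_\exit G^*\big]+O(R^3)\la\\
&-\big(cR^2/4-O(R^3)\big)\PP(\far)-\big(cR^6/C-O(r)\big)\PP(\noisy).
\end{align*}
Recall that $r=R^7$ and $M>\eta$. Substituting in \eqref{start} gives
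\[u'(k)\le\Phi_{\la,z}(u')(k)-(cR^6/C)\,\theta_{\la,z}(k).\]
Now \eqref{lower} follows from \eqref{comp} and $u'(\bar k)=0$.

\medskip\noindent\emph{Step 6: conclusion.} Since $\la,\mu\le r^{nN+1}$, Lemma~\ref{cramer} and \eqref{upper} provide $z$ with $\|z-x\|\le r$ and $\Gamma_\la(z)(\bar k)\le O(R^7)$. This contradicts \eqref{lower}.
\end{proof}

\paragraph{Proof of Theorem 3.} Add the spectators, so that only the bound on $b_\la$ has to be proved. We may assume that $\la\vee\mu$ is small. Set $\eta=(\la\vee\mu)^{1/\kappa}$. By Theorem~\ref{minmax}, after increasing $\kappa$ we have $\|v_\la-v\|\le\eta$ and $\|v_\mu-v\|\le\eta$.

Let $w=b_\mu(k,\si)$. By Lemma~\ref{risk}\,$(i)$, $f_{\mu,\eta,0}(w,k)=0$. By Proposition~\ref{main}, $f_{\la,3\eta,0}(w+y,k)\le18N\eta$ for some $y$ with $|y|\le\eta$. Lemma~\ref{risk}\,$(ii)$ then gives a profile $\si'$ with $b_\la(k,\si')\le w+C\sqrt\eta$. The theorem holds with $\alpha=1/(2\kappa)$. \hfill$\square$

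\section{The limit set}\label{sec4}

\subsection{Existence of the limit}
We first pass from discounted games to finite horizons. The argument is a quantitative form of the Tauberian theorem for nonexpansive operators \cite{Ziliotto}.

\begin{lemma}\label{finite}
Let $\alpha\le1$ be as in Theorem 3. With the error $CT^{-\alpha/3}$, the conclusion of Theorem~3 holds in both directions between the $T$-stage game and the $\frac1T$-discounted game.
\end{lemma}

\begin{proof}
Add the spectators. Let $\mathcal B_\la(k)$ and $\mathcal B^t(k)$ be the sets of best-reply vectors of all profiles in the $\la$-discounted game and in the $t$-stage game. For two such families, let $\dist$ be the infimum of the $e\ge0$ such that, at each state, for every $w$ in either set there is $w'\le w+e$ in the other. Let $\Psi(\la,\mathcal B)(k)$ be the set of vectors
\[\Big(\max_{a^i}\E_x[\la g^i+(1-\la)w'^i\,|\,a^i]\Big)_i,\qquad x\in X,\quad w'(a,k')\in\mathcal B(k'),\]
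or its convex hull in the version with lotteries. Then $\mathcal B_\la=\Psi(\la,\mathcal B_\la)$ and $\mathcal B^t=\Psi(1/t,\mathcal B^{t-1})$. Consequently
\[t\,\dist(\mathcal B^t,\mathcal B_\la)\le|1-\la t|+(t-1)\dist(\mathcal B^{t-1},\mathcal B_\la).\]
Let $p=\lceil T^{1-\alpha/2}\rceil$ and $Q=\lceil T/p\rceil$. For $(j-1)p<t\le jp$, use this inequality with $\la_j=1/(jp)$, so that $|1-\la_jt|\le1/j$. By Theorem~3, switching from $\la_j$ to $\la_{j+1}$ at $t=jp<T$ adds at most $Cjp\,\la_j^\alpha\le CT^{1-\alpha}$. Therefore
\[T\,\dist(\mathcal B^T,\mathcal B_{\la_Q})\le p(1+\log Q)+CQT^{1-\alpha}\le CT^{1-\alpha/3}.\]
Since $\la_Q\le1/T$, one more use of Theorem~3 finishes the proof.
\end{proof}

\paragraph{Proof of Theorem 1.} Fix $k$ and omit it from the notation. Let
\[\mathcal G_\la:=\{(w,\ep):\ep\ge0,\ w\in\Eq^\ep_\la\},\]
and define $\mathcal G_T$ in the same way. By Theorem~3, the Hausdorff distance between $\mathcal G_\la$ and $\mathcal G_\mu$ is at most $C(\la\vee\mu)^\alpha$. So $\mathcal G_\la$ converges to a closed set $\mathcal G$. By Lemma~\ref{finite}, after dividing $\alpha$ by $3$, the distances from $\mathcal G$ to $\mathcal G_\la$ and to $\mathcal G_T$ are less than $e_\la:=C\la^\alpha$ and $CT^{-\alpha}$. We continue with the discounted games; the other case is identical.

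Define $\Eq^\ep:=\{w:(w,\ep)\in\mathcal G\}$. These sets are compact and nondecreasing in $\ep$. They are nonempty because discounted equilibria exist. The map $\ep\mapsto\Eq^\ep$ is right-continuous because $\mathcal G$ is closed. If $\ep\ge e_\la$, then every point of $\Eq^{\ep-e_\la}$ is within $e_\la$ of $\Eq^\ep_\la$, and every point of $\Eq^\ep_\la$ is within $e_\la$ of $\Eq^{\ep+e_\la}$. This proves $(i)$. It also proves $(ii)$ at every $\ep>0$ where $\ep\mapsto\Eq^\ep$ is continuous.

At a discontinuity, the distance from some point of $\mathbb Q^N$ to $\Eq^\ep$ has a jump. These distances are countably many monotone functions of $\ep$, so the discontinuities are countable. With lotteries, each $\mathcal G_\la$ is convex, and so is $\mathcal G$. Hence $(1-t)\Eq^\ep+t\Eq^0\subset\Eq^{(1-t)\ep}$ for $t\in[0,1]$, and there are no discontinuities. \hfill$\square$

\subsection{Characterization of the limit}
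In this section lotteries are available. We show that the payoff of a stable profile is close to a promise of small risk.

\begin{lemma}\label{stable}
Let $\mu\le\delta\le\eta^2/36$, and let $\si$ be $\delta$-stable at rate $\mu$ from $k$. There is a position $(w,k)$ with $w\le\ga_\mu(k,\si)+3\eta$ and $f_{\mu,\eta,4\sqrt\delta}(w,k)\le8N\sqrt\delta/\eta$.
\end{lemma}

\begin{proof}
Write $h=f_{\mu,\eta,4\sqrt\delta}$ and $\Lambda=8N/(\eta\sqrt\delta)$. For a node $\nu$ with state $k_\nu$, let $p(\nu)$ be the probability, starting at $\nu$, that an irregular stage is played before the end. For $c\in[0,\eta]$, set $w(\nu,c):=(\ga(\nu)+\eta+c)\vee v(k_\nu)$. We claim that
\begin{equation}\label{claim}
h(w(\nu,c),k_\nu)\le\Lambda p(\nu)+1-c/\eta.
\end{equation}
The lemma follows by taking $c=\eta$ and averaging over the first lottery. Indeed, $h$ is convex, and the maximum with $v$ has an effect only when \eqref{IR} fails.

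Let $s\ge0$ be the supremum of the positive parts of the left side minus the right side of \eqref{claim}. Consider $(\nu,c)$ for which the right side is less than $1$. Then \eqref{IR} holds at $\nu$, and $w(\nu,c)=\ga(\nu)+\eta+c$. Let $\nu'$ be the next node. Let $Z$ be the event that \eqref{IND} fails now or \eqref{IR} fails at $\nu'$, for some player. Then
\begin{equation}\label{prec}
p(\nu)\ge(1-\mu)\big(\PP(Z)+\E[\one_{Z^c}\,p(\nu')]\big).
\end{equation}
Call an action $a^i$ \emph{bad} if $\PP(Z|a^i)>\sqrt\delta$. Let $\beta$ be the probability that $Z$ occurs or that somebody plays a bad action. By Markov's inequality, $\beta\le2N\PP(Z)/\sqrt\delta$. Since $\Lambda p(\nu)<c/\eta$, \eqref{prec} shows that $c':=c-2\beta$ is nonnegative.

At $\nu'$, promise player $i$ the amount $v^i(k')$ if $a^i$ is bad, and $w^i(\nu',c')$ otherwise. Average these promises over the next lottery to obtain $w'(a,k')$. Let $\psi^i(a^i)=0$ for bad actions, and
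\[\psi^i(a^i):=\ga^i(\nu,a^i)-\ga^i(\nu)+\PP(Z|a^i)\]
for the others. Then $|\psi^i|\le2\sqrt\delta$. Also $\E[\psi^i]\le2\beta$, because $\ga^i(\nu,a^i)-\ga^i(\nu)$ has mean zero. Set $t^i:=\psi^i-\E[\psi^i]$.

If $a^i$ is not bad, the left side of \eqref{move} is at most $\ga^i(\nu)+\eta+c'+\psi^i(a^i)$. If $a^i$ is bad, it is at most $\ga^i(\nu)+2\delta$ by \eqref{IR}. In both cases it is at most $w^i(\nu,c)+t^i(a^i)$. We have thus defined a $(\mu,\eta,4\sqrt\delta)$-move. By the convexity of $h$,
\begin{align*}
h(w(\nu,c),k_\nu)&\le(1-\mu)\big(\beta+\Lambda\,\E[\one_{Z^c}\,p(\nu')]+1-c'/\eta+s\big)\\
&\le\Lambda p(\nu)+1-c/\eta+(1-\mu)s,
\end{align*}
where we used $\beta+2\beta/\eta\le\Lambda\PP(Z)$ and \eqref{prec}. Hence $s\le(1-\mu)s$, and $s=0$.
\end{proof}

\paragraph{Proof of Theorem 2.} Let $w\in\Eq^0(k)$ and $\delta>0$. By Theorem~1, for any $\ep>0$ and all small $\mu$, there is an $\ep$-equilibrium $\si$ at rate $\mu$ whose payoff is within $\delta$ of $w$. Let $b^i(\nu)$ be the best-reply payoff from the node $\nu$. Along the play, set
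\[U_m:=b^i(\nu_m)-\ga^i(\nu_m),\qquad V_m:=b^i(\nu_m)-\ga^i(\nu_m,a^i_m),\]
with $U_m=V_m=0$ after the end. The sequence $U_1,V_1,U_2,V_2,\dots$ is a nonnegative supermartingale, and $\E[U_1]\le\ep$. By the maximal inequality, with probability at least $1-2N\ep/\delta$ it stays below $\delta/2$ for every player. On that event \eqref{IND} holds, since its left side is $|U_m-V_m|$. So does \eqref{IR} when $\mu$ is small, since its left side is at most $b^i(\nu_m)+\mu+\|v_\mu-v\|$. Taking $\ep=\delta^2/(2N)$ shows that $\si$ is $\delta$-stable.

Conversely, suppose that $w$ satisfies the condition, and add the spectators. They satisfy \eqref{IND} exactly, and \eqref{IR} with error $\mu+\|v_\mu-v\|$. So the condition also holds in the enlarged game. Fix a small $\eta$ and take $\delta$ sufficiently small in terms of $\eta$. Apply in turn Lemma~\ref{stable}, Proposition~\ref{main} with $\la=\mu$, and Lemma~\ref{risk}\,$(ii)$. We obtain a profile $\si'$ with
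\[b_\mu(k,\si')\le\ga_\mu(k,\si)+C\sqrt\eta\]
for all players, including the spectators. Hence $\si'$ is a $C\sqrt\eta$-equilibrium whose payoff is within $C\sqrt\eta$ of $w$. Letting $\eta\to0$ gives $(w,0)\in\mathcal G$. \hfill$\square$

\subsection{Exact equilibria}
We finally show that lotteries do not make the tolerance in Theorem~1 superfluous.

\begin{proposition}\label{example}
There is a four-player stochastic game in which, with lotteries, $\Eq^0_\la(k)$ has no limit as $\la\to0$.
\end{proposition}

\begin{proof}
Rewards can be rescaled, so we do not confine them to $[0,1]$. Write $\beta=1-\la$. Two states, the initial state $k$ and a state $k_1$, have zero rewards.

In state $k$, players $1$, $2$ and $4$ each accept or refuse. If all three accept, play moves to $k_1$. Otherwise the next two rewards are $(1,-1.1,-1,0)$ and $(0,1.1,-1,0)$, and all later ones are $(0,0,-1,0)$. This stream is worth $(\la,-1.1\la^2,-1,0)$.

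In state $k_1$, player $1$ chooses \emph{in} or \emph{out}, and player $3$ chooses one of five actions. In the table, a starred vector is an absorbing state with that reward, and ``coin'' means that play returns to $k_1$ or moves to $(0,0,0,0)^*$ with equal probabilities.
\[
\begin{array}{l|cc}
 &\text{in}&\text{out}\\\hline
\text{stop}&(1,-1,0,0)^*&(1,-1,0,0)^*\\
\text{low}&\text{coin}&(0,0,0,0)^*\\
\text{high}&\text{coin}&(1,0,0,0)^*\\
\text{bet on in}&(0,0,1,-1)^*&(0,0,-1,-1)^*\\
\text{bet on out}&(0,0,-1,-1)^*&(0,0,1,-1)^*
\end{array}
\]

Consider an equilibrium from $k_1$ whose payoff $u$ has $u^4\ge0$. Player $3$ never bets on the equilibrium path, so her continuation payoff there is $0$. As betting is not profitable, player $1$ mixes evenly at every node of the path with state $k_1$. Always playing \emph{in} is therefore a best reply. Let $\tau\in\{0,1,\dots,\infty\}$ be the number of returns to $k_1$ before player $3$ stops, when player $1$ always plays \emph{in} and the coin always returns. Then
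\begin{equation}\label{curve}
u^1=\beta\,\E[(\beta/2)^\tau],\qquad u^2=-\beta\,\E[(\beta/4)^\tau].
\end{equation}
Conversely, each constant $\tau=m$ arises from an equilibrium with $u^3=u^4=0$. Player $1$ mixes evenly, and player $3$ stops after $m$ returns. Before that, player $3$ mixes \emph{low} and \emph{high} so as to make player $1$ indifferent.

An equilibrium from $k$ can reach $k_1$ only if some equilibrium from $k_1$ satisfies
\begin{equation}\label{entry}
u^1\ge\la,\qquad u^2\ge-1.1\la^2,\qquad u^4\ge0,
\end{equation}
since otherwise somebody prefers to refuse. If \eqref{entry} is feasible, unanimous acceptance gives an equilibrium in which player $3$ gets $0$. If it is not, she gets $-\beta$ in every equilibrium. We show that both cases occur for arbitrarily small $\la$.

Put $y_m=(\beta/2)^m$, with $y_\infty=0$. For each $m$, the equation $\la=\beta y_m$ has a solution $\la\le2^{-m}$. For this rate, $\tau=m$ gives $u^1=\la$ and $u^2=-\la^2\beta^{-m-1}$. So \eqref{entry} is feasible when $m$ is large.

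The equation $\la=\beta(y_m+y_{m+1})/2$ also has a solution $\la\le2^{-m}$. For this rate, let $t=\la/\beta$, and suppose that $u^1\ge\la$ and $u^4\ge0$. Then $\E[y_\tau]\ge t$. Since $(y_\tau-y_m)(y_\tau-y_{m+1})\ge0$, \eqref{curve} gives
\[-u^2\ge\beta\,\E[y_\tau^2]\ge\beta\,(2t^2-y_my_{m+1})=\big(\tfrac{10}9+o(1)\big)\la^2.\]
As $\frac{10}9>1.1$, \eqref{entry} is infeasible when $m$ is large.
\end{proof}

\end{document}
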